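# The ball multiplier problem and radial $L_p$-multipliers on free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the ball multiplier problem for free groups. The Fourier projection onto words of length at most $N$ has norm comparable to $N^{\sigma(p)}$ on $L_p(\mathcal L\mathbb F_r)$, where
$$\sigma(p)=\max\Big\{\big|\tfrac12-\tfrac1p\big|,\ 3\big|\tfrac12-\tfrac1p\big|-\tfrac12\Big\}.$$
These projections are therefore uniformly bounded only for $p=2$. We also characterize all bounded radial multipliers for $4\le p<\infty$ and the dual range. For every $1<p<\infty$ we obtain a Hörmander–Mikhlin theorem with the optimal smoothness threshold, and the critical Bochner–Riesz index.

## 1. Introduction

Let $\mathbb F_r$ be the free group of rank $2\le r\le\infty$, with word length $|g|$ and regular representation $\lambda$. Let $L_p=L_p(\mathcal L\mathbb F_r,\tau)$. Define $A\lambda_g=|g|\lambda_g$, so that the radial Fourier multipliers are the operators $m(A)$. Put
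$$S_N=1_{[0,N]}(A),\qquad P_N=1_{\{N\}}(A),\qquad U_t=e^{itA}.$$
We write $\|T\|_{p\to p}$ and $\|T\|_{\mathrm{cb},p}$ for the norm and the completely bounded norm on $L_p$.

The *free ball multiplier problem* asks for which $p$ the $S_N$ are uniformly bounded. It goes back to Junge, Nielsen, Ruan and Xu [JNRX], who asked whether the group elements, ordered by length, form a Schauder basis of $L_p$.

### Previous results

- Kuhn [K] and Bożejko–Fendler [BF] studied $S_N$ on the commutative subalgebra of radial elements. There it is uniformly bounded exactly for $3/2<p<3$ (for the endpoints, see Ricard's observation reported in [GLPPWZ]). This left the problem open for $3/2<p<3$, $p\ne2$.
- González-Pérez, Lyu, Parcet, Pérez-García, Wang and Zhao [GLPPWZ] proved uniform boundedness in that range for mixed radial–angular norms.
- González-Pérez, Parcet, Pérez García and Wang [GPPW] expect failure for every $p\ne2$, as in Fefferman's theorem [F]. They showed that Schur multipliers cannot detect it, since the associated Herz–Schur multipliers are uniformly bounded for all $1<p<\infty$.
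- For general symbols, Haagerup, Steenstrup and Szwarc [HSS] characterized complete boundedness at $p=\infty$. For finite $p$, Junge, Le Merdy and Xu [JLX] treated holomorphic symbols, and Arhancet [A2] found the order of the norms of the damped phases $e^{(-t+i\vartheta)A}$. The Hörmander–Mikhlin theorem of Mei, Ricard and Xu [MRX] concerns symbols depending on the first few syllables of a word. As noted in [GLPPWZ], no such theorem with finite smoothness was available for the word length.

### New results

**Theorem A.** *For $1\le p\le\infty$ and $N\ge1$, with constants depending only on $p$,*
$$\|S_N\|_{p\to p}\asymp\|S_N\|_{\mathrm{cb},p}\asymp\|P_N\|_{p\to p}\asymp N^{\sigma(p)}.$$
*Moreover, there is $x\in C^*_\lambda(\mathbb F_r)$ with $\sup_N\|S_Nx\|_p=\infty$ for every $p>2$.*

In particular, for finite $r$ and $p\neq2$, no enumeration of $\mathbb F_r$ by nondecreasing length is a Schauder basis of $L_p$.

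Fix a smooth even function $\phi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Let $\varphi(u)=(\phi(u)-\phi(2u))1_{u>0}$. Then $\varphi$ is supported in $[1/2,2]$, and $\sum_{k\ge0}\varphi(2^{-k}n)=1$ for $n\ge1$. For a symbol $m$ and $k\ge0$, put
$$\kappa_k(t)=\sum_n m(n)\varphi(2^{-k}n)e^{int},\qquad w_k(t)=1+2^k|\sin t|.$$
With $p'$ the conjugate exponent, define
$$[F]_k=2^{-k/p}\Big(\int_{-\pi}^{\pi}|F|^{p'}w_k^{2-p'}\,dt\Big)^{1/p'},\qquad \|m\|_{(p)}=|m(0)|+\sup_{k\ge0}\,[\kappa_k]_k .$$

**Theorem B.** *Let $4\le p<\infty$. For every $m:\mathbb N_0\to\mathbb C$,*
$$\|m(A)\|_{p\to p}\asymp\|m(A)\|_{\mathrm{cb},p}\asymp\|m\|_{(p)}.$$
*For finite $r$, these quantities are also comparable to the norm of $m(A)$ on the radial elements of $L_p$. The exponent $4$ is optimal: for each $2<p<4$ there is a radial multiplier that is bounded on radial elements but unbounded on $L_p$.*

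For $m$ defined on $[0,\infty)$ and continuous on $(0,\infty)$, let
$$\|m\|_{\mathcal H^\nu}=|m(0)|+\sup_{R>0}\|\varphi\, m(R\,\cdot)\|_{H^\nu(\mathbb R)},$$
where $H^\nu$ is the $L_2$-Sobolev space.

**Theorem C.** *Let $1<p<\infty$, $p\neq2$.*

1. *The estimate $\|m(A)\|_{\mathrm{cb},p}\lesssim\|m\|_{\mathcal H^\nu}$ holds if $\nu>\sigma(p)+\frac12$. It fails, even for the ordinary norm, if $0\le\nu<\sigma(p)+\frac12$.*
2. *The Bochner–Riesz means $(1-A^2/R^2)_+^\delta$, $R>0$, are uniformly completely bounded on $L_p$ if $\delta>\sigma(p)$. They are not uniformly bounded if $0\le\delta<\sigma(p)$.*

Thus Mikhlin's condition with two derivatives suffices for all $1<p<\infty$. We do not treat the two equality cases in Theorem C.

The lower bound in Theorem A for $2<p<4$ comes from an explicit polynomial, a sphere with a slowly varying phase (Section 3). The upper bounds come from a bilinear $L_4$ estimate for the wave group $U_t$ (Section 4). The form of Theorem B, and its derivation from weighted space-time estimates, are modelled on the Euclidean work of Garrigós–Seeger [GS] and Heo–Nazarov–Seeger [HNS].

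## 2. Conventions and quoted results

A *polynomial* is a finite sum $x=\sum_g\hat x(g)\otimes\lambda_g$ with $\hat x(g)\in M_d$. Its degree is the largest length that occurs. We also write $\tau$ for $\mathrm{Tr}\otimes\tau$, and $|x|^2=x^*x$. The norm $\|T\|_{\mathrm{cb},p}$ is the supremum over $d$ of the norms of $\mathrm{id}_{M_d}\otimes T$. Implicit constants depend only on the exponents and on fixed cutoff functions, never on $d$ or $r$.

Radial multipliers are symmetric for the pairing $\tau(xy)$, so their norms at $p$ and $p'$ agree. **We assume $p\ge2$ from now on.** The inclusion $\mathbb F_2\subset\mathbb F_r$ preserves length, so lower bounds for $\|m(A)\|_{p\to p}$ need only be proved for $r=2$. Note that $U_\pi$ is a trace-preserving automorphism and that $(U_tx)^*=U_{-t}(x^*)$.

We use complex interpolation, including its bilinear form, and the following results.

**(F1)** The maps $e^{-tA}$, $t\geq0$, are unital, completely positive and trace-preserving [H]. For $|z|<1$ one has $\|z^A\|_{\mathrm{cb},\infty}\le|1-z^2|/(1-|z|^2)$ [HSS].

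**(F2)** The projection onto the reduced words beginning with a given letter is bounded on $L_p$ for $1<p<\infty$ [MR, Theorem 4.1].

**(F3)** For $1<p<\infty$, the operator $A$ has a completely bounded $H^\infty$ calculus on $L_p$ on every sector of half-angle greater than $\pi|\frac12-\frac1p|$. See [JLX, Theorem 10.12], and [A1, Theorem 4.1], which covers $\mathbb F_\infty$ and hence gives constants independent of $r$.

**(F4)** Let $1<s<\infty$. For each positive $b\in L_{s'}(M_d\otimes\mathcal L\mathbb F_r)$ there is $\tilde b$ with $e^{-tA}b\le\tilde b$ for all $t>0$ and $\|\tilde b\|_{s'}\lesssim\|b\|_{s'}$ [JX2, §5]. By duality, for positive $a_k$ and any $t_k>0$,
$$\Big\|\sum e^{-t_kA}a_k\Big\|_s\lesssim\Big\|\sum a_k\Big\|_s .$$

**(F5)** For $2\le p<\infty$ and independent random signs, the Khintchine inequality [LP] states that
$$\mathbb E\Big\|\sum\pm x_k\Big\|_p\asymp\|(x_k)\|_{cr,p}:=\max\Big\{\Big\|\sum|x_k|^2\Big\|_{p/2}^{1/2},\Big\|\sum|x_k^*|^2\Big\|_{p/2}^{1/2}\Big\}.$$

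**(F6)** Let $r<\infty$ and $q=2r-1$. The radial subalgebra is $L_\infty(0,\pi)$, and the trace has density comparable to $\sin^2t$. For $n\ge1$, the element $\chi_n=q^{-n/2}\sum_{|g|=n}\lambda_g$ corresponds to
$$\frac{c(t)e^{int}-c(-t)e^{-int}}{2i\sin t},\qquad c(t)=e^{it}-q^{-1}e^{-it}.$$
See [FP] or [GLPPWZ, §2.1].

From (F1), duality and interpolation we get, for all $p$ and $R>0$,
$$\|e^{-A/R}U_t\|_{\mathrm{cb},p}\le1+R|\sin t|.\tag{2.1}$$
If $f$ is smooth and supported in $[-2,2]$, Fourier inversion for $e^uf(u)$ gives $f(u)=\int h(v)e^{-u+iuv}dv$ with $|h(v)|\lesssim\|f\|_{C^3}(1+|v|)^{-3}$. Hence
$$\|f(A/R)U_t\|_{\mathrm{cb},p}\lesssim\|f\|_{C^3}(1+R|\sin t|).\tag{2.2}$$

## 3. The counterexample

In this section the group is $\mathbb F_2=\langle a,b\rangle$ and coefficients are scalar. Let $\varepsilon:\mathbb F_2\to\mathbb Z$ be the homomorphism with $\varepsilon(a)=\varepsilon(b)=1$. For a reduced word $g=g_1\cdots g_n$, put
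$$\Theta(g)=\sum_{l=1}^n l\,\varepsilon(g_l).$$
When $uv$ is reduced as written,
$$\Theta(uv)=\Theta(u)+\Theta(v)+|u|\,\varepsilon(v).\tag{3.1}$$
Fix $N\ge2$ and define
$$\omega=\frac1{2\sqrt N},\qquad y_n=3^{-n/2}\sum_{|g|=n}e^{i\omega\Theta(g)}\lambda_g\quad(n\ge1).$$
Then $\|y_n\|_2^2=4/3$. We will test $P_n$ on $y_ny_n^*y_n$.

Take a uniformly random reduced word of given length and given first letter. The signs $\varepsilon_l=\varepsilon(g_l)$ form a Markov chain on $\{\pm1\}$ that keeps its value with probability $2/3$. We call it the *sign chain*. The same holds when the word is read backwards from a given last letter. There is an absolute $c>0$ such that, for all real $\theta_l$,
$$\Big|\mathbb E\exp\Big(i\sum\theta_l\varepsilon_l\Big)\Big|\lesssim\exp\Big(-c\sum\sin^2\theta_l\Big).\tag{3.2}$$
To see this, choose the parity of $l$ that carries at least half of $\sum\sin^2\theta_l$. Condition on the signs of the other parity. The remaining signs, apart from the fixed initial one, are independent, and each equals $1$ with some probability $\rho\in[1/5,4/5]$. Now use $|\rho e^{i\theta}+(1-\rho)e^{-i\theta}|^2=1-4\rho(1-\rho)\sin^2\theta$.

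**Lemma 3.1.** $P_n(y_ny_n^*y_n)=\frac{4n+17}{9}\,y_n$.

*Proof.* Fix $g$ with $|g|=n$. Its coefficient in $y_ny_n^*y_n$ is
$$3^{-3n/2}\sum e^{i\omega(\Theta(h)-\Theta(h')+\Theta(g'))},$$
summed over words $h,h',g'$ of length $n$ with $h'^{-1}g'=h^{-1}g$.

Write $h=wu$ and $g=wv$, where $w$ is the longest common prefix and $|u|=|v|=j$. Then $h'=w'u$ and $g'=w'v$ with $|w'|=|w|$. By (3.1), $\Theta(g')-\Theta(h')=\Theta(g)-\Theta(h)$. So every term of the sum equals $e^{i\omega\Theta(g)}$.

The number of terms is $4\cdot3^{n-1}$ for $j=0$ and $3^n$ for $j=n$. For $0<j<n$ there are $2\cdot3^{j-1}$ choices of $u$ and $2\cdot3^{n-j-1}$ choices of $w'$. The total is $3^n(4n+17)/9$. ∎

**Lemma 3.2.** $\|y_n\|_6^6\lesssim N^2$ *for $n\le N$.*

Without the phase, the sixth moment would be of order $n^3$.

*Proof.* Let $h_j(l)=\min(l,2j+1-l)$ and
$$W_j=3^{-j}\sum_{|\gamma|=2j}\exp\Big(i\omega\sum_{l=1}^{2j}h_j(l)\varepsilon(\gamma_l)\Big)\lambda_\gamma .$$
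Each $W_j$ is self-adjoint. If $\gamma=uv^{-1}$ is reduced and $|u|=|v|=j$, the pairs contributing to $\gamma$ in $y_ny_n^*$ are $(uw,vw)$ with $|w|=n-j$. They all have phase $\Theta(u)-\Theta(v)=\sum h_j(l)\varepsilon(\gamma_l)$. Counting the words $w$ gives
$$y_ny_n^*=\sum_{j=0}^nc_jW_j,\qquad c_j\in\{\tfrac23,1,\tfrac43\}.$$
The quantity $|\tau(W_iW_jW_k)|$ is symmetric in its indices. So it suffices to sum it over $i\le j\le k\le n$. Put $\ell=j-i$ and $m=k-j$.

Three words of lengths $2i,2j,2k$ with product $e$ can be written uniquely as reduced products
$$uv^{-1},\qquad vw^{-1},\qquad wu^{-1}.$$
Here $|u|=i+k-j$, $|v|=i+j-k$ and $|w|=k+\ell$. The only further constraint is that the nonempty words among $u,v,w$ have distinct last letters. There are $O(3^{i+j+k})$ such triples.

Fix $u$, $v$ and the last letter of $w$, and average over the rest of $w$. The sign $\varepsilon(w_l)$ enters the phase with coefficient $\theta_l=\omega(h_k(l)-h_j(l))$. In particular,
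$$\theta_{j+l}=(2l-1)\omega\quad(1\le l\le m),\qquad \theta_{k+l}=2m\omega\quad(1\le l\le \ell).$$
By (3.2),
$$|\tau(W_iW_jW_k)|\lesssim\exp\Big(-c\,\ell\sin^2(2m\omega)-c\sum_{l=1}^m\sin^2((2l-1)\omega)\Big).$$
We sum this over $0\le i,\ell,m\le N$.

- The terms with $m=0$ contribute $O(N^2)$.
- If $1\le m\le\pi/(4\omega)$, the sum over $\ell$ is $O((m\omega)^{-2})$. These terms contribute $O(N\omega^{-2})=O(N^2)$.
- If $m>\pi/(4\omega)$, the last sum in the exponent is $\gtrsim1/\omega$. These terms contribute $O(N^3e^{-c'\sqrt N})=O(1)$. ∎

**Lemma 3.3.** $\max(\|y_{N-1}\|_1,\|y_N\|_1)\gtrsim1$.

*Proof.* We use an approximate form of the Wronskian (Cassini) identity for Chebyshev polynomials. Let $\alpha$ be the trace-preserving automorphism $\lambda_g\mapsto e^{i\omega\varepsilon(g)}\lambda_g$, and put
$$C=\alpha(y_N)\,y_N^*-\alpha(y_{N-1})\,y_{N+1}^* .$$
We claim that
$$|\tau(C)|\ge1,\qquad\|C\|_2\lesssim1.\tag{3.3}$$

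For $g$ uniform of length $N$ we have $\mathbb E\,\varepsilon_k\varepsilon_l=3^{-|k-l|}$, so $\mathbb E\,\varepsilon(g)^2\le2N$. The second term of $C$ has trace zero. Therefore
$$\operatorname{Re}\tau(C)=\tfrac43\,\mathbb E\cos(\omega\varepsilon(g))\ge\tfrac43(1-N\omega^2)=1 .$$

The element $C$ is supported on words of even length at most $2N$. Its $13$ coefficients of length at most $2$ are bounded by $\|C\|_1\le8/3$. Now let $|\gamma|=2j$ with $2\le j\le N$, and put
$$\Xi(\gamma)=\sum_{l=1}^{2j}\min(l+1,\,2j+1-l)\,\varepsilon(\gamma_l).$$
In both terms of $C$, the pairs contributing to $\gamma$ are $(uw,vw)$ with $\gamma=uv^{-1}$ and $|w|=N-j$. Each has weight $3^{-N}$. By (3.1), its phase, divided by $\omega$, is
$$\Theta(uw)+\varepsilon(uw)-\Theta(vw)=\Theta(u)+\varepsilon(u)-\Theta(v)+(|u|-|v|+1)\varepsilon(w).$$

- In the first term, $|u|=|v|=j$. This expression equals $\Xi(\gamma)+\varepsilon(w)$, and the constraint on $w$ is $w_1\notin\{\gamma_j^{-1},\gamma_{j+1}\}$.
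- In the second term, $|u|=j-1$ and $|v|=j+1$. It equals $\Xi(\gamma)-\varepsilon(w)$, and the constraint is $w_1\notin\{\gamma_{j-1}^{-1},\gamma_j\}$. Replace every letter of $w$ by its inverse. The expression becomes $\Xi(\gamma)+\varepsilon(w)$, with constraint $w_1\notin\{\gamma_{j-1},\gamma_j^{-1}\}$.

For $j=N$ the two contributions cancel. For $j<N$ we obtain
$$\hat C(\gamma)=3^{-N}e^{i\omega\Xi(\gamma)}\big(Z(\gamma_{j-1})-Z(\gamma_{j+1})\big),\qquad Z(s)=\sum_{|w|=N-j,\ w_1=s}e^{i\omega\varepsilon(w)}.$$
Two sign chains in opposite states can be coupled to merge at the next step with probability $2/3$. The expected number of positions where they differ is then at most $3/2$. Hence $|Z(s)-Z(s')|\le3^{N-j-1}\cdot3\omega$, and $|\hat C(\gamma)|\le3^{-j}\omega$. So $\|P_{2j}C\|_2^2\le\frac43\omega^2$. Since $N\omega^2=1/4$, summing over $j$ proves (3.3).

Hölder's inequality gives $1\le\|C\|_1^2\le\|C\|_{2/3}\|C\|_2$, so $\|C\|_{2/3}\gtrsim1$. The triangle and Hölder inequalities for exponents below one [FK, Theorems 4.9 and 4.2] give
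$$\|C\|_{2/3}^{2/3}\le(\|y_N\|_1\|y_N\|_2)^{2/3}+(\|y_{N-1}\|_1\|y_{N+1}\|_2)^{2/3}.$$
The lemma follows. ∎

**Proposition 3.4.** *Let $2\le p\le4$ and $N\ge2$. For some $n\in\{N-1,N\}$,*
$$\|P_n:L_{p'}\to L_1\|\gtrsim N^{1/2-1/p}.\tag{3.4}$$
*Consequently, $\|S_N\|_{p\to p}\gtrsim\|P_N\|_{p\to p}\gtrsim N^{1/2-1/p}$.*

*Proof.* Choose $n$ with $\|y_n\|_1\gtrsim1$ and let $x=y_ny_n^*y_n$. Lemma 3.1 gives $\|P_nx\|_1\gtrsim N$. By Lemma 3.2 and Hölder's inequality, $\|y_n\|_v\lesssim N^{1/2-1/v}$ for $2\le v\le6$. Since $4\le3p'\le6$,
$$\|x\|_{p'}=\|y_n\|_{3p'}^3\lesssim N^{1/2+1/p}.$$
This proves (3.4), and hence $\|P_n\|_{p\to p}\gtrsim N^{1/2-1/p}$.

Let $E$ be the projection onto the words beginning with $a^{-1}$. For every symbol $m$ and polynomial $z$,
$$m(A+1)z=\lambda_a^*\,m(A)\big(\lambda_a(z-Ez)\big)+\lambda_b^*\,m(A)(\lambda_bEz).$$
By (F2), $\|m(A+1)\|_{p\to p}\lesssim\|m(A)\|_{p\to p}$ for every $1<p<\infty$. Since $P_N=S_N-S_{N-1}$, we obtain in that whole range
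$$\|P_{N-1}\|_{p\to p}\lesssim\|P_N\|_{p\to p}\lesssim\|S_N\|_{p\to p}.\tag{3.5}$$
This gives the last assertion. ∎

By interpolation with $L_2$, this already shows that the $S_N$ are uniformly bounded only for $p=2$.

## 4. A bilinear estimate for the wave group

We return to arbitrary $r$ and matrix coefficients. Let $I=[-\pi/2,\pi/2]$ and
$$B_t(x,y)=(U_{-t}x)(U_ty)-xy .$$
In particular, $B_t(x^*,x)=|U_tx|^2-|x|^2$.

**Proposition 4.1.** *For all polynomials $x,y$ we have $P_0B_t(x,y)=0$. For all integers $K\ge1$,*
$$\int_I\|S_KB_t(x,y)\|_2^2\,\frac{dt}{t^2}\lesssim K\,\|x\|_4^2\,\|y\|_4^2 .$$

*Proof.* We split products according to how many letters survive, in the spirit of the paraproducts of [MR]. Given $g,h$, write $g=uw$, $h=w^{-1}v$ and $gh=uv$, all reduced. Put $\ell(g,h)=|u|$. This is the length of the longest common prefix of $g$ and $gh$. For $1\le j\le|\gamma|$, let
$$C_j(\gamma)=\sum_{gh=\gamma,\ \ell(g,h)\ge j}\hat x(g)\hat y(h).$$
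Let $x_u$ denote the part of $x$ supported on words beginning with $u$. If $u$ is the prefix of $\gamma$ of length $j$, then $C_j(\gamma)=\widehat{x_uy}(\gamma)$. So for each $j$,
$$\sum_\gamma\|C_j(\gamma)\|_2^2\le\sum_{|u|=j}\|x_uy\|_2^2\le\|x\|_2^2\|y\|_\infty^2 .$$
Define $C'_j(\gamma)$ in the same way, with the condition $|v|\ge j$. By symmetry, $\sum_\gamma\|C_j'(\gamma)\|_2^2\le\|x\|_\infty^2\|y\|_2^2$. Also,
$$C_j(\gamma)=\widehat{xy}(\gamma)-C'_{|\gamma|+1-j}(\gamma).$$

Consider the Hilbert-space-valued bilinear map $(x,y)\mapsto(C_j(\gamma))_{1\le j\le|\gamma|\le K}$. Each coordinate is an absolutely convergent series for $x,y\in L_2$, so the bounds above do not require $x,y$ to be polynomials. The map has norm at most $\sqrt K$ on $L_2\times L_\infty$, and at most $2\sqrt K$ on $L_\infty\times L_2$. Bilinear interpolation gives
$$\sum_{1\le j\le|\gamma|\le K}\|C_j(\gamma)\|_2^2\le4K\|x\|_4^2\|y\|_4^2 .\tag{4.1}$$

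Let $z=e^{it}$ and $n=|\gamma|$. If $gh=\gamma$, then $|h|-|g|=n-2\ell(g,h)$. Moreover,
$$z^{n-2\ell}-1=(z^n-1)+(1-z^2)\sum_{j=1}^\ell z^{n-2j}.$$
The coefficient of $\gamma$ in $B_t(x,y)$ is therefore
$$(z^n-1)\,\widehat{xy}(\gamma)+(1-z^2)\sum_{j=1}^nz^{n-2j}C_j(\gamma).$$
It vanishes for $n=0$. Since $\int_I|z^n-1|^2t^{-2}dt\lesssim n$, the first term contributes $O(K\|xy\|_2^2)$. For the second, use $|1-z^2|\le2|t|$, the orthogonality of the functions $e^{-2ijt}$ on $I$, and (4.1). ∎

This yields a local smoothing estimate with no loss.

**Corollary 4.2.** *If $x$ has degree at most $2N$, then*
$$\int_I\|U_tx\|_4^4\,\frac{N\,dt}{(1+N|t|)^2}\lesssim\|x\|_4^4 .$$

*Proof.* We have $\|U_tx\|_4^2\le\|x\|_4^2+\|B_t(x^*,x)\|_2$. Apply Proposition 4.1 with $K=4N$. ∎

**The upper bounds in Theorem A.** Put $x'=\phi(A/N)x$. Then $S_Nx$ is the integral of $U_tx'$ over $[-\pi,\pi]$ against a Dirichlet kernel of size $O(N/(1+N|t|))$. Since $U_\pi$ is isometric,
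$$\|S_Nx\|_p\lesssim\int_I\frac{N}{1+N|t|}\,\|U_tx'\|_p\,dt .$$
For $p=\infty$, (2.2) bounds this by $O(N)\|x\|_\infty$. For $p=4$, Hölder's inequality, Corollary 4.2 and (2.2) bound it by a constant times
$$\Big(\int_I\frac{N\,dt}{(1+N|t|)^{2/3}}\Big)^{3/4}\|x\|_4\lesssim N^{1/4}\|x\|_4 .$$
Interpolating between $p=2,4,\infty$ gives $\|S_N\|_{\mathrm{cb},p}\lesssim N^{\sigma(p)}$. The same bound follows for $P_N=S_N-S_{N-1}$.

## 5. Summing the dyadic scales

Throughout this section, $4\le p<\infty$ and $s=p/2$. Put
$$Q_k=e^{-2^{-k}A},\qquad \psi(u)=e^{-u}-e^{-2u},\qquad\tilde\psi(u)=\psi(u)(1+e^{-u})^2(2+e^{-2u}).$$
Let $D_k=\psi(2^{-k}A)=Q_k-Q_{k-1}$ and $\tilde D_k=\tilde\psi(2^{-k}A)$. Since $\psi(u)\tilde\psi(u)=(1-e^{-4u})^2-(1-e^{-2u})^2$, telescoping gives
$$\sum_{j\in\mathbb Z}\tilde D_jD_j=1-P_0\quad\text{on polynomials.}\tag{5.1}$$
The sums $\sum_j|\psi(2^{-j}z)|$ and $\sum_j|\tilde\psi(2^{-j}z)|$ are bounded on every sector of half-angle less than $\pi/2$. By (F3), all finite sums $\sum\pm D_j$ and $\sum\pm\tilde D_j$ are uniformly completely bounded on $L_v$ for $2\le v<\infty$. Averaging over the signs and using (F5), we get
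$$\|(D_kx)\|_{cr,v}\lesssim\|x\|_v,\qquad\Big\|\sum D_kx_k\Big\|_v+\Big\|\sum\tilde D_kx_k\Big\|_v\lesssim\|(x_k)\|_{cr,v}.\tag{5.2}$$

For $k\ge0$, let $d\mu_k=2^kw_k^2\,dt$ on $I$.

**Lemma 5.1.** *For $j\in\mathbb Z$ and $k\ge0$,*
$$\Big(\int_I\big\|w_k(t)^{-2}D_jB_t(Q_kx,Q_ky)\big\|_s^s\,d\mu_k(t)\Big)^{1/s}\lesssim2^{-|j-k|/s}\|x\|_p\|y\|_p .$$

*Proof.* For $p=s=\infty$ the estimate follows from (2.1). By bilinear interpolation, it remains to treat $p=4$, $s=2$. Let $\|x\|_4=\|y\|_4=1$ and
$$\beta_n=\int_I\|P_nB_t(Q_kx,Q_ky)\|_2^2\,\frac{dt}{t^2}.$$
Since $w_k^{-4}d\mu_k\lesssim2^{-k}t^{-2}dt$, we must show that
$$\sum_n\psi(2^{-j}n)^2\beta_n\lesssim2^{k-|j-k|}.\tag{5.3}$$
Proposition 4.1 gives $\sum_{n\le K}\beta_n\lesssim K$ for all real $K>0$. As $0\le\psi(u)\le e^{-u}$, the left side of (5.3) is $O(2^j)$. This settles the case $j\le k$.

For $j>k$, write $Q_kx=\sum_{i\ge0}x_i$, where $x_0=\phi(2^{-k}A)Q_kx$ and $x_i=\varphi(2^{-k-i}A)Q_kx$ for $i\ge1$. Then $x_i$ has degree at most $2^{k+i+1}$. Applying (2.2) to $\phi(u)e^{-u}$ and $\varphi(u)e^{-2^iu}$ gives $\|x_i\|_4\lesssim4^{-i}$. Decompose $Q_ky=\sum_l y_l$ in the same way.

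The polynomial $B_t(x_i,y_l)$ has degree at most $2^{k+i+l+2}$. By Proposition 4.1,
$$\Big(\int_I\|AB_t(x_i,y_l)\|_2^2\,\frac{dt}{t^2}\Big)^{1/2}\lesssim2^{3(k+i+l)/2}\,4^{-i-l}.$$
Summing over $i$ and $l$ gives $\sum n^2\beta_n\lesssim2^{3k}$. As $\psi(u)\le u$, the left side of (5.3) is $O(2^{3k-2j})$, which suffices. ∎

The next lemma is a variant of an interpolation inequality used for the noncommutative Rosenthal inequality [JX1]. We will use that $\sum\|a_k\|_s^s\le\|\sum a_k\|_s^s$ for positive $a_k$.

**Lemma 5.2.** *There is $\theta=\theta(s)\in(0,1)$ with the following property. If finitely many bounded self-adjoint operators satisfy $-a_k\le d_k\le a_k$, then*
$$\Big\|\Big(\sum d_k^2\Big)^{1/2}\Big\|_s\le M^{1-\theta}\Delta^\theta,\qquad\text{where } M=\Big\|\sum a_k\Big\|_s,\quad\Delta=\Big(\sum\|d_k\|_s^s\Big)^{1/s}.$$

*Proof.* Normalize the left side to be $1$. For $\epsilon>0$, put $\Sigma=(\epsilon+\sum d_k^2)^{1/2}$ and $\pi_k=\tau(d_k\Sigma^{s-2}d_k)$. Both $\|\Sigma\|_s$ and $\sum\pi_k$ tend to $1$ as $\epsilon\to0$.

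We can write $d_k=a_k^{1/2}u_ka_k^{1/2}$ with $\|u_k\|\le1$. Insert this for the second $d_k$ in $\pi_k=\tau(\Sigma^{(s-3)/2}d_k\,d_k\,\Sigma^{(s-1)/2})$. Cauchy–Schwarz gives
$$\pi_k^2\le\tau(a_k\Sigma^{s-1})\,\tau(a_k\,d_k\Sigma^{s-3}d_k).$$
By Cauchy–Schwarz in $k$ and Hölder's inequality,
$$\Big(\sum\pi_k\Big)^2\le M^2\|\Sigma\|_s^{s-1}\,Y,\qquad Y=\Big(\sum\|d_k\Sigma^{s-3}d_k\|_{s'}^{s'}\Big)^{1/s'}.$$

If $2\le s\le3$, the function $u\mapsto u^{(s-3)/2}$ is operator decreasing. Since $\Sigma^2\ge\epsilon+d_k^2$, we get $d_k\Sigma^{s-3}d_k\le|d_k|^{s-1}$. So $Y\le\Delta^{s-1}$.

If $s>3$, let $\rho=(s-3)/(s-2)$. The three lines lemma for $z\mapsto\Sigma^{z(s-2)/2}d_k$, between $L_s$ and $L_2$, gives
$$\|d_k\Sigma^{s-3}d_k\|_{s'}=\|\Sigma^{(s-3)/2}d_k\|_{2s'}^2\le\pi_k^\rho\,\|d_k\|_s^{2-2\rho}.$$
Since $1/s'=\rho+(2-2\rho)/s$, it follows that $Y\le(\sum\pi_k)^\rho\Delta^{2-2\rho}$.

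In both cases, letting $\epsilon\to0$ gives $1\le M^2\Delta^b$ for some $b=b(s)>0$. Take $\theta=b/(2+b)$. ∎

**Proposition 5.3.** *For finitely many $k\ge0$, let $\|h_k\|_{L_{p'}(\mu_k)}\le1$ and*
$$T_k=\int_Ih_k(t)\,w_k(t)^{-1}\,U_tQ_k\,d\mu_k(t).$$
*Then $\|(T_kx_k)\|_{cr,p}\lesssim\|(x_k)\|_{cr,p}$ for all polynomials $x_k$.*

*Proof.* Taking adjoints replaces $h_k(t)$ by $\overline{h_k(-t)}$. So it suffices to prove that $\|\sum|T_kx_k|^2\|_s\lesssim X$, where $X=\|\sum|x_k|^2\|_s$.

Let $g_k=|h_k|^{2-p'}$. Since $(2-p')s'=p'$, we have $\|g_k\|_{L_{s'}(\mu_k)}\le1$. The operator Cauchy–Schwarz inequality gives
$$|T_kx_k|^2\le\int_Ig_kw_k^{-2}\,|U_tQ_kx_k|^2\,d\mu_k=b_k+e_k,$$
where
$$b_k=\Big(\int_Ig_kw_k^{-2}d\mu_k\Big)|Q_kx_k|^2,\qquad e_k=\int_Ig_kw_k^{-2}\,B_t(Q_kx_k^*,Q_kx_k)\,d\mu_k .$$
The scalar factor in $b_k$ is at most $(\int_I2^kw_k^{2-p}dt)^{1/s}\lesssim1$. Also $|Q_kx_k|^2\le Q_k|x_k|^2$ by complete positivity. So (F4) gives $\|\sum b_k\|_s\lesssim X$.

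Put $a_k=2b_k+e_k$ and $M=\|\sum a_k\|_s<\infty$. Both $b_k$ and $b_k+e_k$ are positive, so $-a_k\le e_k\le a_k$ and $|T_kx_k|^2\le a_k$. It remains to show that $M\lesssim X$.

Fix $n\in\mathbb Z$ and let $d_k=D_{k+n}e_k$. By Hölder's inequality and Lemma 5.1, $\|d_k\|_s\lesssim2^{-|n|/s}\|x_k\|_p^2$. Hence
$$\Big(\sum\|d_k\|_s^s\Big)^{1/s}\lesssim2^{-|n|/s}X .$$
On the other hand, $\pm d_k\le(Q_{k+n}+Q_{k+n-1})a_k$. By (F4), the sum of these majorants has $L_s$-norm $O(M)$. Now (5.2) and Lemma 5.2 give
$$\Big\|\sum_k\tilde D_{k+n}D_{k+n}e_k\Big\|_s\lesssim M^{1-\theta}\big(2^{-|n|/s}X\big)^\theta .$$
Each $e_k$ is a polynomial with $P_0e_k=0$. Summing over $n$ and using (5.1), we get $\|\sum e_k\|_s\lesssim M^{1-\theta}X^\theta$. Thus $M\lesssim X+M^{1-\theta}X^\theta$, and so $M\lesssim X$. ∎

## 6. Proofs of Theorems B and A

For $\eta\in C_c^\infty(0,\infty)$ and $k\geq0$, Poisson summation shows that
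$$V_k^\eta(t)=\sum_n\eta(2^{-k}n)e^{int}\quad\text{satisfies}\quad|V^\eta_k(t)|\lesssim2^k(1+2^k|t|)^{-3}\quad(|t|\le\pi).\tag{6.1}$$
We have $[F]_k=2^{-k/p}\|w_k^{1-2/p}F\|_{p'}$ and $w_k(t+t')\le w_k(t)w_k(t')$. So Young's inequality gives, for normalized convolution on the circle,
$$[F*V_k^\eta]_k\lesssim[F]_k.\tag{6.2}$$

**Sufficiency in Theorem B.** Assume $\|m\|_{(p)}\le1$, and put $m_k(n)=m(n)\varphi(2^{-k}n)$. Choose $\eta$ equal to $e^u/\psi(u)^2$ on $[1/2,2]$, and let $\tilde\kappa_k=\kappa_k*V_k^\eta$. Then $[\tilde\kappa_k]_k\lesssim1$, and
$$m_k(A)=D_k\Big(\frac1{2\pi}\int_{-\pi}^\pi\tilde\kappa_k(-t)\,U_tQ_k\,dt\Big)D_k .$$
Split the circle into $I$ and $\pi+I$. The middle factor becomes $T_k+U_\pi T_k'$, where $T_k$ and $T_k'$ have the form in Proposition 5.3 with densities
$$h_k(t)=\frac{\tilde\kappa_k(-t)}{2\pi\,2^kw_k(t)},\qquad h_k'(t)=\frac{\tilde\kappa_k(-t-\pi)}{2\pi\,2^kw_k(t)}.$$
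Their norms in $L_{p'}(\mu_k)$ are at most $[\tilde\kappa_k]_k$. For a polynomial $x$, only finitely many $m_k(A)x$ are nonzero. By (5.2) and Proposition 5.3,
$$\Big\|\sum_km_k(A)x\Big\|_p\lesssim\|(T_kD_kx)\|_{cr,p}+\|(T_k'D_kx)\|_{cr,p}\lesssim\|(D_kx)\|_{cr,p}\lesssim\|x\|_p .$$
Adding $m(0)P_0$ gives $\|m(A)\|_{\mathrm{cb},p}\lesssim1$.

**Necessity in Theorem B.** We may assume $r<\infty$. Suppose $m(A)$ has norm at most $1$ on the radial elements of $L_p$, hence also on those of $L_{p'}$. Then $|m|\le1$, which bounds $m(0)$, $[\kappa_0]_0$ and $[\kappa_1]_1$.

For $k\ge2$, let $f=\sum_n\varphi(2^{-k}n)\chi_n$. By (F6) and (6.1),
$$\|f\|_{p'}^{p'}\lesssim\int_0^\pi2^{kp'}(1+2^kt)^{-3p'}t^{2-p'}dt\lesssim2^{k(2p'-3)}.$$
The element $m(A)f$ corresponds to $F(t)/(2i\sin t)$, where $F(t)=(c\kappa_k)(t)-(c\kappa_k)(-t)$. Therefore
$$\int_{-\pi}^\pi|F|^{p'}|\sin t|^{2-p'}dt\lesssim2^{k(2p'-3)}.$$
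Use this where $|\sin t|\ge2^{-k}$, and use $|F|\lesssim2^k$ elsewhere. The result is $[F]_k\lesssim1$.

The frequencies of $c\kappa_k$ lie in $[2^{k-2},2^{k+2}]$, while those of its reflection are negative. So $c\kappa_k=F*V_k^\eta$ if $\eta=1$ on $[1/4,4]$. Since $|c|\ge2/3$, (6.2) gives $[\kappa_k]_k\lesssim1$. This proves all the equivalences in Theorem B.

**Optimality of the exponent $4$.** Let $2<p<4$. On radial elements, $P_N$ is the rank-one orthogonal projection onto $\chi_N$, so its norm there is $O(\|\chi_N\|_p)$. By (F6), $|\chi_N|\lesssim\min(N,1/\sin t)$. Thus
$$\|\chi_N\|_p\lesssim N^{\max(0,1-3/p)}\log(N+1)=o(N^{1/2-1/p}).$$
If every symbol bounded on radial elements were bounded on $L_p$, the closed graph theorem would make the two multiplier norms equivalent. This contradicts Proposition 3.4. Theorem B is proved. ∎

**End of the proof of Theorem A.** The upper bounds were proved in Section 4. The lower bounds are trivial for $N=1$, and for $2\le p\le4$ they are Proposition 3.4.

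Let $4<p<\infty$ and $m=1_{\{N\}}$. For some $k$ with $2^k\asymp N$, the function $|\kappa_k|$ is a constant that is at least $1/2$. Hence $\|m\|_{(p)}\gtrsim N^{1-3/p}$. Theorem B and (3.5) give the lower bounds. For $p=\infty$, apply $\|T\|_{8\to8}^2\le\|T\|_{4\to4}\|T\|_{\infty\to\infty}$ to $T=S_N$ and $T=P_N$.

Finally, let $2<p\le4$. By (3.4), duality and Kaplansky's density theorem, the maps $P_n:C_\lambda^*(\mathbb F_2)\to L_p$ are not uniformly bounded. By Banach–Steinhaus, the elements $x$ with $\sup_n\|P_nx\|_p=\infty$ form a dense $G_\delta$ set. Intersecting these sets over $p=2+1/j$, $j\geq1$, gives the required element. ∎

## 7. Proof of Theorem C

**Part 1, sufficiency for $p\ge4$.** Here $\nu>3/2-3/p>1/2$. Assume $\|m\|_{\mathcal H^\nu}\le1$ and put $f_k=\varphi\,m(2^k\cdot)$. Poisson summation gives $\kappa_k(t)=2^k\sum_l\hat f_k(2^k(2\pi l-t))$. For $|t|\le\pi$ we have
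$$(1+|l|)(1+2^k|t|)\lesssim1+2^k|2\pi l-t|.$$
Cauchy–Schwarz in $l$ therefore yields
$$\int_{-\pi}^\pi|\kappa_k(t)|^2(1+2^k|t|)^{2\nu}dt\lesssim2^k\|f_k\|_{H^\nu}^2\lesssim2^k .$$
Let $1/v=1/2-1/p$. The hypothesis says that $\nu-1+2/p>1/v$. By Hölder's inequality,
$$[\kappa_k]_k\lesssim2^{-k/p}\,2^{k/2}\,\big\|(1+2^k|t|)^{1-2/p-\nu}\big\|_{L_v}\lesssim2^{-k/p+k/2-k/v}=1 .$$
Now apply Theorem B.

**Part 1, sufficiency for $2<p<4$.** Choose $\eta\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$, and consider the bilinear map
$$\big((f_k)_{k=0}^K,\ x\big)\mapsto\sum_{k=0}^K(\eta f_k)(2^{-k}A)\,x .$$
Let $\epsilon>0$. By Sobolev embedding, the map is bounded from $\ell_\infty(H^{1/2+\epsilon})\times L_2$ to $L_2$. By the previous case, it is bounded from $\ell_\infty(H^{3/4+\epsilon})\times L_4$ to $L_4$. Both bounds are uniform in $K$ and $d$. Interpolation gives a bound from $\ell_\infty(H^{1/2+\sigma(p)+\epsilon})\times L_p$ to $L_p$. Take $f_k=\varphi\,m(2^k\cdot)$, let $K\to\infty$, and add $m(0)P_0$.

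**Part 1, sharpness.** Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\zeta(0)=1$. The symbol $m=\zeta(\cdot-N)$ satisfies $m(A)=P_N$ and $\|m\|_{\mathcal H^\nu}\lesssim N^{\nu-1/2}$. By Theorem A, the estimate forces $\nu\ge\sigma(p)+1/2$.

**Part 2.** The $\mathcal H^\nu$ norm is dilation invariant, and it is finite for $(1-u^2)_+^\delta$ when $\nu<\delta+1/2$. So Part 1 gives the positive statement.

Conversely, suppose the means of order $\delta$ are uniformly bounded. Since $\sigma(p)<1$, we may assume $0\le\delta<1$. Then $\|(v-A^2)_+^\delta\|_{p\to p}\lesssim v^\delta$ for $v>0$. With $\zeta$ as above, Taylor's formula and the beta integral give
$$\zeta(u)=\int_{\mathbb R}\zeta_\delta(v)(v-u)_+^\delta\,dv,\qquad\zeta_\delta(v)=c_\delta\int_v^\infty(t-v)^{-\delta}\zeta''(t)\,dt .$$
The function $\zeta_\delta$ is bounded, vanishes for $v\ge1$, and is $O(|v|^{-2})$ as $v\to-\infty$. In particular it is integrable. Hence
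$$P_N=\zeta\Big(\frac{A^2-N^2}N\Big)=N^{-\delta}\int_{-\infty}^1\zeta_\delta(v)\,(N^2+Nv-A^2)_+^\delta\,dv$$
has norm $O(N^\delta)$. Theorem A gives $\delta\ge\sigma(p)$. ∎
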